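\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title[Growth of Sobolev norms on manifolds of revolution]{Growth of Sobolev norms for the cubic Schr\"odinger equation on the ball and on three--dimensional manifolds of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the cubic NLS in the unit ball of $\R^3$, and on the sphere $\mathbb S^3$, which are arbitrarily small in a Sobolev norm above the energy and later become arbitrarily large. For $H^s$ with $1<s<3/2$ this holds on every compact three--dimensional manifold of revolution with a pole, for every smooth radial potential. No resonance is assumed on the spectrum. The proof combines a generic choice of finitely many excited modes with an averaging theorem.

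MSC: 35Q55, 37K55.
\end{abstract}
\maketitle

\section{Introduction}
We study the transfer of energy to high frequencies for the equation
\begin{equation}\label{nls}
\ii u_t=-\Delta u+Vu+\sigma|u|^2u,\qquad \sigma=\pm1,
\end{equation}
on a compact three--dimensional \emph{manifold of revolution} $M$. By this we mean a ball or a sphere with a smooth metric
\[
dr^2+f(r)^2g_{\mathbb S^2},\qquad 0\le r\le \pi .
\]
The length $\pi$ is a normalisation, obtained by rescaling. The function $f$ is smooth on $[0,\pi]$, positive inside, and has a smooth odd extension at $r=0$ with $f'(0)=1$. For a ball $f(\pi)>0$, and we impose the Dirichlet condition. For a sphere $f$ has a smooth odd extension at $r=\pi$ too, with $f'(\pi)=-1$. The potential $V$ is any smooth real radial function on $M$.

Mass and energy keep a small solution small in $H^1$. The question is whether some bound, uniform in time, also holds in $H^s$ for $s>1$, at least near $u=0$. We show that none does.

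\begin{theorem}\label{main}
Let $M,V,\sigma$ be as above and let $1<s<3/2$. For all $\delta,K>0$ there are $T>0$ and a radial solution $u\in C([0,T];H^s\cap L^\infty)$ of \eqref{nls}, whose initial datum is a finite sum of eigenfunctions of $-\Delta+V$, such that
\begin{equation}\label{growth}
\|u(0)\|_{H^s}\le\delta,\qquad \|u(T)\|_{H^s}\ge K,\qquad \sup_{0\le t\le T}\|u(t)\|_{L^\infty}\le\delta .
\end{equation}
If $V+f''/f$ is constant, the same holds for every $s>1$ when $M$ is a sphere, and for $1<s<5/2$ when $M$ is a ball.
\end{theorem}

The second statement covers, with $V=0$, the round sphere, the Euclidean ball, and the geodesic balls of constant curvature. We stop at $5/2$ in the presence of a boundary so that the phase space is $H^s\cap H^1_0$, with no further compatibility condition.

The growth of Sobolev norms on compact domains is one of the problems in Bourgain's list \cite{Bo}. The first two inequalities in \eqref{growth} were obtained on $\T^2$ by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}; Hani \cite{Ha} calls this property \emph{long--time strong instability}. That construction has been made quantitative \cite{GK} and adapted to other nonlinearities \cite{GHP}, to convolution potentials \cite{Gu} and to certain irrational tori \cite{GG}. For a multiplicative potential, \cite{Pot} obtains the passage from small to large norm when $0<s<1$. Recently Chen \cite{C1,C2} constructed unbounded orbits on the square torus. These constructions rest on the geometry of resonances in the lattice $\Z^2$, which has no counterpart on a curved manifold or in a smooth domain. There one has well--posedness \cite{BGT,An,BB} and, on closed manifolds, upper bounds on the growth \cite{PTV}. To our knowledge Theorem \ref{main} is the first result of type \eqref{growth} for the cubic NLS in a smooth bounded Euclidean domain, or on $\mathbb S^3$. As in \cite{CKSTT} the solution depends on $K$. We do not prove that a single orbit is unbounded.

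Three things change with respect to the torus. First, the radial eigenvalues are only asymptotically perfect squares, and they need not satisfy any exact resonance. We compensate for this by the concentration of the eigenfunctions at the pole, which strengthens the interaction of modes of frequency $L$ by a factor $L$. Second, there is no conserved momentum, so all the solutions of $j^2+l^2=k^2+n^2$ must be taken into account. Third, the frequency shift that one mode induces on another depends on both modes and is as large as the exchange terms, so the toy model of \cite{CKSTT} does not appear.

We excite instead the three modes $1,5,7$ and a binary tree of much weaker high modes. The resonance $1^2+7^2=2\cdot5^2$ allows us to give the mode $7$ the same frequency shift as the high modes. It then drives the mass of the leaves up to the root. The idea of driving a tree of right triangles by a wave with a tuned frequency is due to Chen \cite{C1}, who takes that wave from the integrable NLS on the circle. Unwanted resonances are removed by a generic choice of the sites, that is by showing that finitely many polynomials do not vanish identically. This method is due to M.~Procesi and C.~Procesi \cite{PP1,PP2} and was applied to growth of norms in \cite{GHP}. Dilating a finite resonant set and approximating in $\ell^1$ is the scheme of \cite{CKSTT}.

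In \S\ref{prop} we state what is needed from the normal form, Proposition \ref{nf}, and in \S\ref{aver} we deduce Theorem \ref{main}. The proposition is proved in \S\ref{sites} and \S\ref{dyn}. The estimates on the eigenfunctions are in the Appendix.

\section{The Hamiltonian in radial modes}
For radial $u$ the function $v=fu$ vanishes at $0$ and $\pi$ and solves
\[
\ii v_t=-v''+Qv+\sigma f^{-2}|v|^2v,\qquad Q:=V+f''/f\in C^\infty[0,\pi].
\]
Multiplying $u$ by a phase $e^{\ii ct}$ we may assume that $Q$ has mean zero. Let $\lambda_n,\psi_n$, $n\ge1$, be the Dirichlet eigenvalues and real eigenfunctions of $-\partial_r^2+Q$, with $\frac2\pi\int_0^\pi\psi_n^2=1$. With a suitable choice of signs, the classical asymptotics for smooth $Q$ (see \cite[Ch.~1]{LS}) are
\begin{equation}\label{asym}
\lambda_n=n^2+O(n^{-2}),\qquad \sup_r|\psi_n(r)-\sin nr|=O(n^{-1}).
\end{equation}
Under the second hypothesis of Theorem \ref{main} we have $Q=0$ and $\lambda_n=n^2$.

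The functions $e_n=\psi_n/f$ are the radial eigenfunctions of $-\Delta+V$. Writing $u=\sum u_ne_n$, equation \eqref{nls} becomes $\ii\dot u_n=\partial H/\partial\bar u_n$, where
\begin{equation}\label{ham}
H=\sum_n\lambda_n|u_n|^2+\frac\sigma2\sum_{j,k,l,n}C_{jkln}u_j\bar u_ku_l\bar u_n,\qquad
C_{jkln}:=\frac2\pi\int_0^\pi\frac{\psi_j\psi_k\psi_l\psi_n}{f^2}\,dr .
\end{equation}
For the exponents in Theorem \ref{main}, the domain of $(-\Delta+V+C)^{s/2}$, with $C$ large, is $H^s$ on a sphere and $H^s\cap H^1_0$ on a ball. We may therefore use the equivalent norm
\[
\|u\|_{H^s}^2=\sum_n n^{2s}|u_n|^2 .
\]

At high frequency the coefficients are described by the symmetric function
\[
\gamma(j,k,l,n):=\frac4\pi\int_0^\infty\frac{\sin j\rho\,\sin k\rho\,\sin l\rho\,\sin n\rho}{\rho^2}\,d\rho .
\]
Since $\rho^{-1}\sin j\rho\,\sin k\rho=\frac12\int_{|j-k|}^{j+k}\sin \xi\rho\,d\xi$, Plancherel's formula for the sine transform gives
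\begin{equation}\label{gamma}
\gamma(j,k,l,n)=\tfrac12\,{\rm length}\Big(\big[\,|j-k|,j+k\,\big]\cap\big[\,|l-n|,l+n\,\big]\Big).
\end{equation}
In particular $\gamma(m,m,n,n)=\min(m,n)$.

\subsection{The phase space}
The excited modes will be multiples of a large integer $L$. We work in the space of sequences $z=(z_n)_{n\geq 1}$ with norm
\[
\|z\|:=\sum_n\varpi_n|z_n|,\qquad \varpi_n:=1+n/L .
\]
Set $\Omega_{jkln}:=\lambda_j-\lambda_k+\lambda_l-\lambda_n$. Let $c_M=\frac12$ for a ball and $c_M=1$ for a sphere.

\begin{lemma}\label{coeff}
There is a constant $C$, depending only on $M$ and $V$, such that $\|e_n\|_{L^\infty}\le Cn$ for all $n$ and, for all $j,k,l$ and $L\ge1$,
\begin{align}
\sum_n|C_{jkln}|\,\varpi_n&\le CL^2\,\varpi_j\varpi_k\varpi_l,\label{c1}\\
\sum_n\frac{|C_{jkln}|\,\varpi_n}{1+|\Omega_{jkln}|}&\le CL\,\varpi_j\varpi_k\varpi_l.\label{c2}
\end{align}
Moreover, if $j^2+l^2=k^2+n^2$, then
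\begin{equation}\label{c3}
\lim_{L\to\infty}L^{-1}C_{Lj,Lk,Ll,Ln}=c_M\,\gamma(j,k,l,n).
\end{equation}
\end{lemma}
\begin{proof}
See the Appendix.
\end{proof}

\section{Properties of the resonant normal form}\label{prop}
\begin{definition}
A finite set $S$ of positive integers is \emph{closed} if, whenever $j,k,l\in S$ and $j^2-k^2+l^2=n^2$ with $n\ge0$ an integer, we have $n\in S$. The \emph{normal form} on $S$ is the system
\begin{equation}\label{res}
\ii\frac{dw_n}{d\tau}=\sum_{\substack{j,k,l\in S\\ j^2-k^2+l^2=n^2}}\gamma(j,k,l,n)\,w_j\bar w_kw_l,\qquad n\in S .
\end{equation}
\end{definition}
On a closed set $j^2-k^2+l^2$ never vanishes. The system \eqref{res} does not depend on $M$ or $V$. It conserves $\sum|w_n|^2$ and $\sum n^2|w_n|^2$, so its solutions are global.

\begin{proposition}\label{nf}
Let $s>1$ and $G>0$. There are a closed set $S$, a site $N\in S$, a solution $w$ of \eqref{res} and a time $\tau_*>0$ such that
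\[
N^{s}|w_N(\tau_*)|>G\Big(\sum_{n\in S}n^{2s}|w_n(0)|^2\Big)^{1/2}.
\]
\end{proposition}
\begin{proof}
The set is constructed in Proposition \ref{set} and the solution in \S\ref{end}.
\end{proof}

\section{An averaging theorem}\label{aver}
We now show that every solution of the normal form is realised by \eqref{nls} at high frequency.

\begin{proposition}\label{av}
Let $S$ be closed, $w$ a solution of \eqref{res} and $\tau_*>0$. Let $A=A(L)>0$ satisfy, as $L\to\infty$,
\begin{equation}\label{window}
AL\to0,\qquad\text{and either}\quad A^2L^3\to\infty\quad\text{or}\quad Q=0 .
\end{equation}
Put $\e:=c_MA^2L$. For $L$ large there is a solution $u$ of \eqref{nls} on $[0,\tau_*/\e]$ with the following properties.

i) The datum is supported on the modes $LS$, and $|u_{Ln}(0)|=A|w_n(0)|$.

ii) For $n\in S$ we have $|u_{Ln}(\tau_*/\e)|=A\,(|w_n(\tau_*)|+o(1))$.

iii) $\sup_t\|u(t)\|_{L^\infty}=O(AL)$, and $u$ is continuous with values in $H^m$ for all $m\ge2$ on a sphere, and for $2\le m<5/2$ on a ball.
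\end{proposition}

\begin{proof}
If $\sigma=-1$ we replace $w$ by $\bar w$. In both cases $w$ then solves \eqref{res} with the right hand side multiplied by $\sigma$. Set $u_n(t)=Az_n(\e t)e^{-\ii\lambda_nt}$. In the time $\tau=\e t$ the equations read
\begin{equation}\label{z}
\ii z_n'=\frac{\sigma}{c_ML}\sum_{j,k,l}C_{jkln}\,e^{-\ii\Omega_{jkln}\tau/\e}z_j\bar z_kz_l=:\sigma\big(\mathcal R_n(\tau,z)+\mathcal N_n(\tau,z)\big),
\end{equation}
where $\mathcal R$ collects the terms with $|\Omega_{jkln}|<1/2$. Let $\mathcal G$ be obtained from $\mathcal N$ by multiplying each term by $\ii\e/\Omega_{jkln}$, so that $\partial_\tau\mathcal G=\mathcal N$. By \eqref{c1} and \eqref{c2} these three maps come from trilinear maps on the phase space, with norms
\begin{equation}\label{norms}
\|\mathcal R\|\le C,\qquad\|\mathcal N\|\le CL,\qquad\|\mathcal G\|\le C\e .
\end{equation}
For fixed $z$ they are continuous in $\tau$ by dominated convergence. Thus \eqref{z} is a locally well--posed differential equation in a Banach space.

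Define $y(\tau)$ by $y_{Ln}=w_n$ for $n\in S$, the other entries being zero. Its norm $\sum(1+n)|w_n|$ does not depend on $L$. Fix $R>1+\sup_\tau\|y(\tau)\|$.

We first compute $\mathcal R(\tau,y)$. Take $j,k,l\in S$ and put $d=j^2-k^2+l^2\neq0$. By \eqref{asym}
\[
\Omega_{Lj,Lk,Ll,m}=L^2d-\lambda_m+O(L^{-2}).
\]
For large $L$ this can be smaller than $1/2$ in modulus only if $d>0$ and $m\ge L/2$. It then equals $L^2d-m^2+O(L^{-2})$. Hence it is smaller than $1/2$ exactly when $m^2=L^2d$. In that case $d=n^2$ with $n\in S$, $m=Ln$, and
\[
\Omega_{Lj,Lk,Ll,Ln}/\e=O(A^{-2}L^{-3}).
\]
If $Q=0$ this quotient is zero. So \eqref{window} and \eqref{c3} give, uniformly on $[0,\tau_*]$,
\begin{equation}\label{y}
\|\ii y'-\sigma\mathcal R(\tau,y)\|=o(1).
\end{equation}

Let $z$ solve \eqref{z} with $z(0)=y(0)$. As long as $\tau\le\tau_*$ and $\|z\|\le R$, we have $\|z'\|=O(L)$. By \eqref{norms}
\[
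\int_0^\tau\mathcal N(\tau',z)\,d\tau'=\Big[\mathcal G(\tau',z(\tau'))\Big]_0^\tau-\int_0^\tau d_z\mathcal G(\tau',z)[z']\,d\tau'=O(\e L),
\]
and $\e L=c_M(AL)^2\to0$. Together with \eqref{y} this yields
\[
\|z(\tau)-y(\tau)\|\le o(1)+CR^2\int_0^\tau\|z-y\|\,d\tau' .
\]
By Gronwall's lemma $\|z-y\|=o(1)$. Hence $\|z\|$ never reaches $R$, and the solution exists up to $\tau_*$. This proves i) and ii). Since $\|e_n\|_{L^\infty}\le CL\varpi_n$, we also get $\|u\|_{L^\infty}\le CALR$.

Finally, the spaces $H^m$ in iii) (intersected with $H^1_0$ on a ball) are algebras preserved by the linear flow, and $\||u|^2u\|_{H^m}\le C\|u\|_{L^\infty}^2\|u\|_{H^m}$. The local $H^m$ solution with datum $u(0)$ therefore persists as long as it is bounded. It coincides with $u$, because bounded solutions are unique by Gronwall's lemma in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{nf} with $G=K/\delta$. Define $a>0$ by $a^2\sum n^{2s}|w_n(0)|^2=\delta^2$ and take $A=aL^{-s}$. Then $AL\to0$ because $s>1$, and $A^2L^3\to\infty$ when $s<3/2$. So \eqref{window} holds in both cases of the theorem. The solution given by Proposition \ref{av} has $\|u(0)\|_{H^s}=\delta$. At $T=\tau_*/\e$, for $L$ large,
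\[
\|u(T)\|_{H^s}\ge(LN)^s|u_{LN}(T)|=aN^s\big(|w_N(\tau_*)|+o(1)\big)>K .
\]
The bound in $L^\infty$ follows from iii).
\end{proof}

\begin{remark}
For general $Q$, condition \eqref{window} confines the amplitude to $L^{-3/2}\ll A\ll L^{-1}$. This range is nonempty because the coefficients in \eqref{c3} grow like $L$. In the planar disk they grow at most logarithmically, and the argument gives no $s>1$.
\end{remark}

\section{The generic sites}\label{sites}
By a \emph{tree} $\cT$ we mean a finite rooted tree in which each vertex $v$ is either a leaf or an \emph{inner} vertex with two children $v0,v1$. The root is denoted by $\emptyset$. We look for integers $n_v$ such that
\begin{equation}\label{quartet}
n_{v0}^2+n_{v1}^2=n_v^2+7^2\qquad\text{for every inner vertex }v .
\end{equation}

\begin{proposition}\label{set}
Let $\cT$ be the complete binary tree of depth $g\ge1$. There are numbers $b_v>0$, with $b_\emptyset=1$ and
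\begin{equation}\label{slopes}
b_{v0}^2+b_{v1}^2=b_v^2,\qquad b_{v0}^2,\ b_{v1}^2\le\tfrac23b_v^2,
\end{equation}
and, for infinitely many positive integers $N$, distinct integers $n_v=b_vN+O(1)$ larger than $7$, with $n_\emptyset=N$, such that \eqref{quartet} holds and:

i) The set $S=\{1,5,7\}\cup\{n_v:v\in\cT\}$ is closed.

ii) The only relations $j^2+l^2=k^2+n^2$ in $S$ with $k\notin\{j,l\}$ are, up to order, $5^2+5^2=1^2+7^2$ and the relations \eqref{quartet}.
\end{proposition}

We first solve the problem with linear forms in place of integers, and then specialise.

\subsection{A tree of linear forms}
Call $1,5,7$ the \emph{low} indices. To the low indices and to the vertices of a tree we attach linear forms in two variables $X,Y$. We put $\ell_m=mY$ for $m$ low and $\ell_\emptyset=X$. Given an angle $\theta_v\in(0,\pi/2)$ for each inner vertex, we put
\begin{equation}\label{split}
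\ell_{v0}=\cos\theta_v\,\ell_v+\sin\theta_v\,\ell_7,\qquad \ell_{v1}=\sin\theta_v\,\ell_v-\cos\theta_v\,\ell_7 .
\end{equation}
Thus $\ell_{v0}^2+\ell_{v1}^2=\ell_v^2+\ell_7^2$, and the coefficient $b_v$ of $X$ in $\ell_v$ is positive.

A \emph{triple} is a list of indices $(j,k,l)$, not all low, with $k\notin\{j,l\}$. It defines the binary quadratic form
\[
P_{jkl}:=\ell_j^2-\ell_k^2+\ell_l^2 .
\]
The triple is \emph{special} if, for some inner vertex $v$, either $\{j,l\}=\{v0,v1\}$ and $k\in\{v,7\}$, or $\{j,l\}=\{v,7\}$ and $k\in\{v0,v1\}$.

\begin{lemma}\label{forms}
For every tree the angles can be chosen, with $\frac13<\cos^2\theta_v<\frac23$, so that:

a) The squares of the forms $\ell_j$ are pairwise distinct.

b) The form $P_{jkl}$ is nondegenerate for every triple which is not special.

c) All the $\ell_j(X,1)$ are integers for $X$ in an infinite arithmetic progression.
\end{lemma}

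\begin{proof}
If the tree consists of the root alone, each $P_{jkl}$ is one of
\[
-X^2+(j^2+l^2)Y^2,\qquad X^2+(m^2-k^2)Y^2\ \ (m\ne k),\qquad 2X^2-k^2Y^2,
\]
and the lemma holds. We proceed by induction, giving two children to a leaf $v$. Write $\theta=\theta_v$, $x=\ell_{v0}$, $y=\ell_{v1}$ and $\Sigma=\ell_v^2+\ell_7^2$. We use $\ell_v,\ell_7$ as coordinates. Then $\Sigma$ has the identity matrix, $x$ is the unit vector $(\cos\theta,\sin\theta)$, and $y^2=\Sigma-x^2$. Clearly a) excludes only finitely many values of $\theta$.

\smallskip
\noindent\emph{Property b).} Consider a triple containing a new index, and write its form as
\[
P=P_0+\alpha x^2+\alpha'y^2=B+\kappa x^2,\qquad B=P_0+\alpha'\Sigma,\quad\kappa=\alpha-\alpha',
\]
where $P_0$ is the sum of the terms with an old index. Neither $B$ nor $\kappa$ depends on $\theta$.

If $\kappa=0$, then $\{j,l\}=\{v0,v1\}$ and $k$ is old. If the triple is not special, then $k\notin\{v,7\}$ and $P=P_{vk7}$. The old triple $(v,k,7)$ is not special because $v$ was a leaf. So $P$ is nondegenerate by induction.

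If $\kappa\ne0$, then
\[
\det P=\det B+\kappa\,B(-\sin\theta,\cos\theta)
\]
is a trigonometric polynomial in $\theta$. Suppose that it vanishes identically. Then $B$ is constant on the unit circle, so $B=\beta\Sigma$ with $\beta^2+\kappa\beta=0$. This means
\begin{equation}\label{alt}
P_0=-\alpha'\Sigma\qquad\text{or}\qquad P_0=-\alpha\Sigma .
\end{equation}
We go through the possible triples.
\begin{itemize}
\item If no entry is old, then $P_0=0$ and $\{\alpha,\alpha'\}=\{2,-1\}$. This contradicts \eqref{alt}.
\item If one entry is old, then $P_0$ has rank one. This contradicts \eqref{alt}.
\item If the only new entry is $j$ (or, symmetrically, $l$), then $P_0=\ell_l^2-\ell_k^2$. This form is not zero, by a), and it is not definite. Again \eqref{alt} fails.
\item If the only new entry is $k$, then $P_0=\ell_j^2+\ell_l^2\neq0$, and \eqref{alt} gives $\ell_j^2-\ell_7^2+\ell_l^2=\ell_v^2$. Assume $7\notin\{j,l\}$. Then $(j,7,l)$ is an old triple with a degenerate form. Hence $j,l$ are the children of an old inner vertex, which by a) is $v$. This is impossible since $v$ was a leaf. So $7\in\{j,l\}$, and a) gives $\{j,l\}=\{v,7\}$. The triple is special.
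\end{itemize}
Therefore b) also excludes only finitely many values of $\theta$.

\smallskip
\noindent\emph{Property c).} On the old progression $\ell_v(X,1)$ takes the values $n+mh$, $h\in\Z$, where $n$ and $m>0$ are fixed integers. Take a large prime $\mu$ and a positive multiple $\nu<\mu$ of $2m$, and set
\[
(p,q,r)=(\mu^2-\nu^2,\ 2\mu\nu,\ \mu^2+\nu^2),\qquad\cos\theta=p/r,\quad\sin\theta=q/r .
\]
Then $r$ is prime to $pm$. The ratios $\nu/\mu=\tan(\theta/2)$ are dense in $(0,1)$. So we can arrange that $\frac13<\cos^2\theta<\frac23$ and that $\theta$ is not one of the excluded angles. Restrict $h$ to the class modulo $r$ for which $r$ divides $p\ell_v+7q$, where $\ell_v=n+mh$. Since
\[
p\,(q\ell_v-7p)=q\,(p\ell_v+7q)-7r^2,
\]
$r$ also divides $q\ell_v-7p$. Both forms \eqref{split} are thus integral on the smaller progression.
\end{proof}

\subsection{Specialisation}
\begin{proof}[Proof of Proposition \ref{set}]
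Take the forms of Lemma \ref{forms} and put $n_v=\ell_v(N,1)$, with $N$ in the progression. Then \eqref{quartet} and \eqref{slopes} hold. For $N$ large the $n_v$ are distinct and exceed $7$.

We claim that, for infinitely many $N>0$ in the progression, none of the numbers $P_{jkl}(N,1)$ with $(j,k,l)$ not special is the square of an integer. Suppose not. There are finitely many triples, so by the pigeonhole principle there are a polynomial $F(X)=P_{jkl}(X,1)$ of this kind and an $h>0$ such that $F(N)$ and $F(N+h)$ are both squares for infinitely many $N>0$. As $\deg F\le2$, the integer $\sqrt{F(N+h)}-\sqrt{F(N)}$ is bounded. So it takes some value $e$ infinitely often, and for these $N$
\[
2e\sqrt{F(N)}=F(N+h)-F(N)-e^2 .
\]
If $e=0$ then $F$ is constant. If $e\ne0$ then $F$ is the square of an affine function. In both cases $P_{jkl}$ is degenerate, against Lemma \ref{forms}. This proves the claim.

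Fix such an $N$, large. If $k\in\{j,l\}$, or if the triple is special, the number $n_j^2-n_k^2+n_l^2$ is the square of an element of $S$ (here $n_m=m$ for $m$ low). It remains to consider $j,k,l$ all low with $k\notin\{j,l\}$. The values of $j^2-k^2+l^2$ are then $-47,-23,1,25,49,73,97$. The squares among them all come from $5^2+5^2=1^2+7^2$.
\end{proof}

\section{Dynamics of the normal form}\label{dyn}
Let $S$ be given by Proposition \ref{set}. We write $w_v$ for $w_{n_v}$ and $I_n=|w_n|^2$. The parent and the sibling of $v$ are denoted by $v^-$ and $v^*$. A term containing a vertex which does not exist is zero.

By \eqref{gamma} we have $\gamma(5,5,1,7)=1$. Since $|b_{v0}-b_{v1}|<b_v<b_{v0}+b_{v1}$, we also have $\gamma(n_{v0},n_{v1},n_v,7)=7$ for $N$ large. Hence \eqref{res} is
\begin{equation}\label{sys}
\begin{aligned}
\ii w_1'&=\omega_1w_1+w_5^2\bar w_7,\\
\ii w_5'&=\omega_5w_5+2w_1w_7\bar w_5,\\
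\ii w_7'&=\omega_7w_7+w_5^2\bar w_1+14\sum_{v}w_{v0}w_{v1}\bar w_v,\\
\ii w_v'&=\omega_{n_v}w_v+14\,\big(w_{v0}w_{v1}\bar w_7+w_{v^-}\bar w_{v^*}w_7\big),
\end{aligned}
\end{equation}
where $\omega_n:=2\sum_{m\in S}\min(m,n)I_m-nI_n$. The low sites contribute to every $\omega_{n_v}$ the same amount
\[
\omega_\infty:=2(I_1+5I_5+7I_7).
\]

\subsection{The three low sites}
Set the tree variables to zero and write $w_n=\sqrt{I_n}e^{\ii\vartheta_n}$, $\varphi=2\vartheta_5-\vartheta_1-\vartheta_7$. The equations become $I_n'=\partial_{\vartheta_n}h$, $\vartheta_n'=-\partial_{I_n}h$, with
\[
h=\sum_{m,n}\min(m,n)I_mI_n-\frac12\sum_nnI_n^2+2I_5\sqrt{I_1I_7}\cos\varphi,\qquad m,n\in\{1,5,7\}.
\]
The quantities $J_1=I_1+I_5+I_7$ and $J_2=2I_1+I_5$ are conserved. For fixed $J=(J_1,J_2)$ we obtain the \emph{reduced system}
\begin{equation}\label{red}
I_1'=-\partial_\varphi h,\qquad\varphi'=Dh,\qquad D:=\partial_{I_1}-2\partial_{I_5}+\partial_{I_7},
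\end{equation}
where $D$ is the derivative in $I_1$ at fixed $J$. Put $\nu_n:=\partial_{I_n}h-\omega_\infty$.

\begin{lemma}\label{pump}
There are positive actions $I_1^*,I_5^*$ and $I_7^*=1$ such that $(I_1^*,0)$ is a nondegenerate local maximum of $h$ as a function of $(I_1,\varphi)$ at fixed $J$, and $\nu_7=0$ at this point.
\end{lemma}

\begin{proof}
At $\varphi=0$ we have $\partial_\varphi h=0$ and
\begin{align*}
\nu_1&=-I_1-8I_5-12I_7+I_5\sqrt{I_7/I_1},\\
\nu_5&=-5I_5-4I_7+2\sqrt{I_1I_7},\\
\nu_7&=-7I_7+I_5\sqrt{I_1/I_7}.
\end{align*}
Take $(I_1,I_5,I_7)=(\xi^2,7/\xi,1)$ with $\xi>0$. Then $\nu_7=0$ and
\[
Dh=\nu_1-2\nu_5+\nu_7=-\xi^{-2}\,(\xi^4+4\xi^3+4\xi^2-14\xi-7).
\]
The polynomial equals $-12$ at $\xi=1$ and $29$ at $\xi=2$. We choose for $\xi$ a root in between, which gives a critical point.

At $\varphi=0$ we have $\partial_\varphi^2h<0$ and $D\partial_\varphi h=0$. On the quadratic part of $h$ the operator $D^2$ gives $12-28=-16$. The function $\Gamma=\sqrt{I_1I_7}$ is concave and $D\Gamma>0$, so $D^2(I_5\Gamma)=-4D\Gamma+I_5D^2\Gamma<0$. The Hessian is therefore negative definite.
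\end{proof}

\subsection{A phase shift}
Fix $g$ and $\rho_*>0$. Here the implicit constants depend on $g$, on the forms $\ell_v$ and on $\rho_*$, but not on $N$ or on the small parameter $\eta>0$. Let $w$ be the solution of \eqref{sys} with
\begin{equation}\label{data}
w_n(0)=\sqrt{I_n^*}\quad(n=1,5,7),\qquad w_v(0)=\begin{cases}\ii\eta&\text{if $v$ is a leaf},\\0&\text{otherwise.}\end{cases}
\end{equation}
Set $\Theta(\tau):=\int_0^\tau\omega_\infty\,d\tau'$. The tree moves on the time scale $1/\eta$. The next lemma shows that the mode $7$ stays in phase with it for that long.

\begin{lemma}\label{phase}
For $\eta$ small, $N$ large and $0\le\tau\le\rho_*/(14\eta)$,
\[
w_v=O(\eta)\quad(v\in\cT),\qquad w_7\,e^{\ii\Theta}=1+O(\eta).
\]
\end{lemma}

\begin{proof}
The first two equations in \eqref{sys} show that $J_2$ is conserved by the full system. So is
\[
\sum_{n\in S}(n^2-49)I_n=-24J_2+\sum_v(n_v^2-49)|w_v|^2 .
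\]
All the $n_v$ are comparable to $N$, so $w_v=O(\eta)$ for all times. Conservation of the total mass then gives $J=J^*+O(\eta^2)$, where $J^*$ is the initial value.

The tree contributes $2n\sum_v|w_v|^2$ to $\omega_n$ for $n$ low, and a cubic term to the equation of $w_7$. Both are $O(\eta^2)$, uniformly in $N$. Let $\zeta=(I_1-I_1^*,\varphi)$. As long as $\zeta$ stays in a fixed small neighbourhood of $0$, we get
\begin{equation}\label{zeta}
\zeta'=Z(\zeta)+O(\eta^2),\qquad(\vartheta_7+\Theta)'=-\nu_7(J^*,\zeta)+O(\eta^2),
\end{equation}
where $Z$ is the vector field \eqref{red} at $J=J^*$.

The function $E(\zeta)=h(J^*,0)-h(J^*,\zeta)$ is a first integral of $Z$, and is comparable to $|\zeta|^2$ by Lemma \ref{pump}. Thus $E'=O(\eta^2\sqrt E)$. Since $\zeta(0)=0$, we obtain $|\zeta|=O(\eta^2\tau)=O(\eta)$. In particular $\zeta$ stays in the neighbourhood on the whole interval, and $I_7=1+O(\eta)$.

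This bound alone would allow the phase to drift by $O(1)$, so we need one more step. Let $\mathsf B=dZ(0)$, which is invertible, and let $\mathsf b$ be the differential of $-\nu_7(J^*,\cdot)$ at $0$. Since $\nu_7(J^*,0)=0$ and $\zeta=O(\eta)$, equations \eqref{zeta} become
\[
\zeta'=\mathsf B\zeta+O(\eta^2),\qquad(\vartheta_7+\Theta)'=\mathsf b\,\zeta+O(\eta^2).
\]
Hence $\vartheta_7+\Theta-\mathsf b\mathsf B^{-1}\zeta$ has derivative $O(\eta^2)$. It vanishes at $\tau=0$, so $\vartheta_7+\Theta=O(\eta)$.
\end{proof}

We now remove the common frequency by setting
\[
w_v(\tau)=\ii\eta\,e^{-\ii\Theta(\tau)}x_v(\rho),\qquad\rho=14\eta\tau .
\]
By Lemma \ref{phase} we have $x_v=O(1)$ and $\omega_{n_v}=\omega_\infty+O(N\eta^2)$. So the last equation in \eqref{sys} becomes
\begin{equation}\label{tree}
\frac{dx_v}{d\rho}=x_{v0}x_{v1}-x_{v^-}\bar x_{v^*}+O(N\eta),\qquad0\le\rho\le\rho_* .
\end{equation}
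Initially $x_v=1$ on the leaves and $x_v=0$ elsewhere.

\subsection{The transfer to the root}\label{end}
Without the error term, the solution of \eqref{tree} is real and depends only on the depth $d$ of the vertex. Its values $X_d$ satisfy
\begin{equation}\label{chain}
\frac{dX_d}{d\rho}=X_{d+1}^2-X_{d-1}X_d,\qquad0\le d\le g,\qquad X_{-1}=X_{g+1}=0,
\end{equation}
with $X_g(0)=1$ and $X_d(0)=0$ for $d<g$. This is a finite dyadic model of the type studied by Katz and Pavlovi\'c \cite{KP}.

\begin{lemma}\label{limit}
We have $X_0(\rho)\to1$ as $\rho\to+\infty$.
\end{lemma}

\begin{proof}
The sum $\sum X_d^2=1$ is conserved, so all the derivatives of the $X_d$ are bounded. Recall that if a function with bounded second derivative has a finite limit at infinity, then its first derivative tends to zero. The function $X_0$ is nondecreasing, so it converges, and $X_1^2=X_0'\to0$. If $X_d\to0$ for some $1\le d<g$, then $X_d'\to0$, and \eqref{chain} gives $X_{d+1}\to0$. Thus $X_d\to0$ for all $d\ge1$. Since $X_0\ge0$, its limit is $1$.
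\end{proof}

\begin{proof}[Proof of Proposition \ref{nf}]
Choose $g\geq1$ with $(2/3)^{g(s-1)}<1/(4G^2)$. Then choose $\rho_*$ with $X_0(\rho_*)>3/4$. Let $N\to\infty$ along the values given by Proposition \ref{set}, and take $\eta=N^{-(s+1)/2}$. Since $s>1$,
\[
N\eta\to0,\qquad N^s\eta\to\infty .
\]
Gronwall's lemma applied to \eqref{tree} gives $x_\emptyset(\rho_*)=X_0(\rho_*)+O(N\eta)$. So for $N$ large, at $\tau_*=\rho_*/(14\eta)$,
\[
N^{2s}|w_N(\tau_*)|^2\ge\tfrac14N^{2s}\eta^2 .
\]
By \eqref{slopes} the numbers $b_v^2$ on the leaves add up to $1$, and each is at most $(2/3)^g$. The datum \eqref{data} therefore satisfies
\[
\sum_{n\in S}n^{2s}|w_n(0)|^2=O(1)+\eta^2\sum_{v\ \rm leaf}n_v^{2s}\le N^{2s}\eta^2\Big((2/3)^{g(s-1)}+o(1)\Big).
\]
Comparing the two estimates proves the proposition for $N$ large.
\end{proof}

\appendix
\section{Estimates on the coefficients}
For $v=\sum_{m\ge1}\hat v(m)\sin mr$ and $i=0,1$, put $|v|_i=\sum m^i|\hat v(m)|$. Let $W_i$ be the corresponding Banach space.

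\begin{lemma}\label{basis}
The linear map $\sin nr\mapsto\psi_n$ is an automorphism of $W_0$ and of $W_1$.
\end{lemma}

\begin{proof}
The even $2\pi$--periodic extension of $Q$ is continuous and piecewise smooth. Its Fourier coefficients are $O(m^{-2})$, so multiplication by $Q$ is bounded on $W_0$. We have $\psi_n\in H^2\cap H^1_0\subset W_1$, and
\[
(\lambda_n-m^2)\hat\psi_n(m)=\widehat{Q\psi_n}(m).
\]
For $n$ large and $m\ne n$ we have $|\lambda_n-m^2|\ge(n+m)/2$, hence
\[
\sum_{m\ne n}(n+m)|\hat\psi_n(m)|\le C|\psi_n|_0 .
\]
By \eqref{asym}, $\hat\psi_n(n)=1+O(1/n)$. Therefore $|\psi_n|_0\le2+Cn^{-1}|\psi_n|_0$ for large $n$, and $|\psi_n|_0$ is bounded. It follows that
\[
|\psi_n-\sin nr|_i\le Cn^{-1}|\sin nr|_i,\qquad i=0,1 .
\]
Since $W_i$ is a weighted $\ell^1$ space, our map is the identity plus a norm limit of operators of finite rank. It is injective because the $\psi_n$ are orthogonal. By the Fredholm alternative it is invertible.
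\end{proof}

\begin{proof}[Proof of Lemma \ref{coeff}]
Lemma \ref{basis} and the inequality $|\sin mr|\le\min(1,m\sin r)$ give
\begin{equation}\label{point}
|\psi_n(r)|\le C\min(1,n\sin r).
\end{equation}
As $f\ge c\sin r$, it follows that $|e_n|\le Cn$ and $\int_0^\pi\psi_n^2f^{-2}\le Cn$.

\smallskip
\noindent\emph{Proof of \eqref{c1}.} Let $|v|=|v|_0+L^{-1}|v|_1$. By Lemma \ref{basis}, $|\sum z_n\psi_n|$ is equivalent to $\|z\|$, uniformly in $L$. So it suffices to prove
\[
|f^{-2}v_1v_2v_3|\le CL^2|v_1|\,|v_2|\,|v_3|,
\]
and it is enough to do so for three sines with frequencies $j\le k\le l$. Write $f^{-2}=\chi/\sin^2r$. The function $\chi=\sin^2r/f^2$ is smooth on $[0,\pi]$ and $\chi'(0)=\chi'(\pi)=0$. Thus its even periodic extension has Fourier coefficients $O(m^{-3})$, and multiplication by $\chi$ is bounded for the norm $|\cdot|$, uniformly in $L\geq1$. The quotient $\sin jr/\sin r$ is a sum of $j$ exponentials with frequencies smaller than $j$ in modulus. Hence
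\[
\Big|\frac{\sin jr}{\sin r}\,\frac{\sin kr}{\sin r}\,\sin lr\Big|\le jk\,(1+3l/L)\le3L^2\varpi_j\varpi_k\varpi_l .
\]

\smallskip
\noindent\emph{Proof of \eqref{c2}.} Let $m_1\le m_2\le m_3$ be the numbers $j,k,l$ in increasing order, and put $n_0=\max(L,3m_3)$. For $n\ge n_0$ we have $1+|\Omega_{jkln}|\ge cn^2\ge cL^2$. By \eqref{c1} these terms contribute at most $C\varpi_j\varpi_k\varpi_l$.

For $n<n_0$ we have $\varpi_n\le3\varpi_{m_3}$. By \eqref{point} and the Cauchy--Schwarz inequality
\[
|C_{jkln}|\le C\sqrt{m_1m_2}\le CL\,\varpi_{m_1}\varpi_{m_2}.
\]
Finally $\sum_n(1+|\lambda-\lambda_n|)^{-1}$ is bounded uniformly in $\lambda\in\R$, because $\lambda_n=n^2+O(1)$. This gives \eqref{c2}.

\smallskip
\noindent\emph{Proof of \eqref{c3}.} In the integral \eqref{ham} for $L^{-1}C_{Lj,Lk,Ll,Ln}$, substitute $r=\rho/L$ on $[0,\pi/2]$. By \eqref{asym} the integrand tends pointwise to $\rho^{-2}\sin j\rho\,\sin k\rho\,\sin l\rho\,\sin n\rho$. By \eqref{point} it is bounded by $C\min(1,\rho^{-2})$. So this half of the interval contributes $\frac12\gamma(j,k,l,n)$ in the limit.

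On a ball the other half contributes $O(1/L)$. On a sphere we substitute $r=\pi-\rho/L$ and obtain the same limit multiplied by $(-1)^{L(j+k+l+n)}$. This sign is $1$, since $j^2+l^2=k^2+n^2$ forces $j+k+l+n$ to be even.
\end{proof}

\end{document}
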